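\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ls}{(-\Delta)^s_p}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{A Liouville theorem for the fractional $p$-Laplacian in the half space and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bounded nonnegative solutions of
\[
\Ls u=f(u)\quad\text{in }\R^N_+,\qquad u=0\quad\text{in }\R^N\setminus\R^N_+,
\]
where $s\in(0,1)$ and $f\ge0$. For $1<p<\frac{2}{1-s}$ we show, under a Lipschitz-type condition on $f$, that every such solution is monotone and satisfies $f(\sup u)=0$. In particular, for $f(u)=u^q$ only the trivial solution exists, for every $q>p-1$ and in every dimension. For monotone solutions no restriction on $p$ is needed. The method also covers $s=1$. There it proves the half space conjecture of Berestycki, Caffarelli and Nirenberg for nonnegative nonlinearities in all dimensions, and it removes the upper bound on $q$ from the Liouville theorem for the $p$-Laplacian.
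\end{abstract}

\section{Introduction}

This paper concerns the problem
\begin{equation}\label{P}
\Ls u=f(u)\ \text{ in }\R^N_+,\qquad u\ge0\ \text{ in }\R^N_+,\qquad u=0\ \text{ in }\R^N\setminus\R^N_+,
\end{equation}
where $\R^N_+=\{x_N>0\}$, $s\in(0,1)$ and $p>1$. With $J(t)=|t|^{p-2}t$ and $K(z)=|z|^{-N-sp}$, the operator is given on suitable functions by
\[
\Ls u(x)=\lim_{\eps\to0^+}\int_{|z|>\eps}J(u(x)-u(x+z))K(z)\,dz .
\]
All equations are understood weakly. For an open set $\Omega$ and $u\in L^\infty(\R^N)\cap W^{s,p}_{loc}(\Omega)$, we write $\Ls u=F$ in $\Omega$ if
\[
\frac12\iint J(u(x)-u(y))(\phi(x)-\phi(y))K(x-y)\,dx\,dy=\int F\phi\,dx\qquad\text{for all }\phi\in C_c^\infty(\Omega).
\]
Inequalities are defined with $\phi\ge0$. A \emph{bounded solution} is a weak solution which is bounded and continuous on $\R^N$. On the nonlinearity we assume:
\begin{itemize}
\item[(F)] $f:[0,\infty)\to[0,\infty)$ is continuous, and there is a nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0^+)=0$ such that
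\[
f(a)-f(b)\le\omega(a)\,(a^{p-1}-b^{p-1})\qquad\text{for }0\le b\le a.
\]
\end{itemize}
The model case is $f(t)=t^q$ with $q>p-1$.

Problem \eqref{P} is the limit problem for blow-up at the boundary of a domain \cite{GS}. For the Laplacian and $f(t)=t^q$, bounded positive solutions were excluded for subcritical $q$ in \cite{GS}, for a larger range in \cite{Dan}, and for all $q>1$ by Chen, Lin and Zou \cite{CLZ}; see also \cite{DSS}. The last two proofs rely on the linearity of the operator and the convexity of $f$. For the fractional Laplacian we refer to \cite{FW,QX,BDGQ}. Much less is known for $p\ne2$. Jarohs \cite{J} proved a strong comparison principle for $\Ls$ and deduced a half space Liouville theorem for decaying solutions of equations with an absorption term. Further comparison and symmetry results were obtained in \cite{CL,BRS,YZ,XY}. Biswas and Quaas \cite{BQ} exclude supersolutions in cones for $q$ below an exponent of Serrin type. Our main result needs no upper bound on $q$, no decay and no convexity.

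\begin{thm}[Liouville theorem]\label{main}
Let $N\ge1$, $s\in(0,1)$, $1<p<\frac2{1-s}$, and let $f$ satisfy \textup{(F)}. Then every bounded solution $u$ of \eqref{P} is nondecreasing in $x_N$, and
\[
\lim_{x_N\to\infty}u(x',x_N)=\sup u\quad\text{for all }x'\in\R^{N-1},\qquad f(\sup u)=0 .
\]
In particular, if $f(t)=t^q$ with $q>p-1$, then $u\equiv0$.
\end{thm}

A bounded monotone solution converges, as $x_N\to\infty$, to an entire solution in one dimension less. The usual strategy is to classify this limit, and this is the source of restrictions on $q$ or $N$. We use instead the following comparison principle, which holds for all $s$ and $p$.

\begin{thm}[Comparison with entire solutions]\label{comp}
Let $s\in(0,1)$, $p>1$, and let $f$ satisfy \textup{(F)}. Let $u$ be a bounded solution of \eqref{P}, and let $U\ge0$ be a bounded solution of $\Ls U=f(U)$ in $\R^N$ which does not depend on $x_N$. If $u\le U$, then
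\[
\sup u\le\inf U .
\]
Consequently, the conclusions of Theorem \ref{main} hold for every $p>1$ if $u$ is nondecreasing in $x_N$.
\end{thm}

We prove this by comparing $u(x)$ with the infimum of $U$ over a ball around $x'$ whose radius depends on $x_N$. For the Laplacian, infima over balls of varying radius go back to Caffarelli's work on free boundaries \cite{Caf}. The new point is a nonlocal version of this device, Lemma \ref{transport}. It concerns only the kernel $K$, and therefore does not depend on the nonlinearity $J$. As in \cite{J}, strict inequalities come from the interaction with a distant set on which the two functions differ. Here this set is the lower half space.

The same comparison applies to the local problem
\begin{equation}\label{Ploc}
-\Delta_pu=f(u)\ \text{ in }\R^N_+,\qquad u\ge0\ \text{ in }\R^N_+,\qquad u=0\ \text{ on }\partial\R^N_+,
\end{equation}
whose solutions we take in $C^1(\overline{\R^N_+})$.

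\begin{thm}\label{local}
Let $f:[0,\infty)\to[0,\infty)$ be locally Lipschitz, and assume that
\begin{enumerate}
\item $1<p\le2$, or
\item $p>2$, $f>0$ on $(0,\infty)$, and $f(t)=o(t^{p-1})$ as $t\to0$.
\end{enumerate}
If $u$ is a bounded solution of \eqref{Ploc} which is nondecreasing in $x_N$, then $u(x',x_N)\to\sup u$ as $x_N\to\infty$, and $f(\sup u)=0$.
\end{thm}

\begin{cor}\label{corloc}
Let $N\ge1$ be arbitrary.
\begin{enumerate}
\item If $p=2$ and $f\ge0$ is locally Lipschitz, then every bounded positive solution of \eqref{Ploc} depends only on $x_N$.
\item If $p>1$, $q>p-1$, $q\ge1$ and $f(t)=t^q$, then \eqref{Ploc} has no bounded positive solution.
\end{enumerate}
\end{cor}

Berestycki, Caffarelli and Nirenberg \cite{BCN97} conjectured that $f(\sup u)=0$ for every bounded positive solution of \eqref{Ploc} with $p=2$. For general $f\ge0$ this was shown for $N\le3$ in \cite{BCN97}, for $N\le5$ in \cite{FV} and for $N\le11$ in \cite{DF}. To our knowledge it was open for $N\ge12$. For $p\neq2$, the second statement was known under an upper bound on $q$ which is finite in high dimensions \cite{FMRS,FMS}.

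Finally, Theorem \ref{main} reduces a priori bounds in domains to the Liouville property in the whole space.

\begin{cor}\label{apriori}
Let $s\in(0,1)$, $1<p<\frac2{1-s}$ and $q>p-1$. Assume that $\Ls u=u^q$ has no nontrivial nonnegative bounded solution in $\R^N$. Let $\Omega$ be a bounded $C^2$ domain, and let $g\in C(\overline\Omega\times[0,\infty))$ satisfy $g(x,t)/t^q\to a(x)>0$ uniformly on $\overline\Omega$ as $t\to\infty$. Then there is $C$ such that $u\le C$ for every nonnegative $u\in C(\R^N)$ with
\[
\Ls u=g(x,u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^N\setminus\Omega .
\]
\end{cor}

\begin{remark}
\begin{enumerate}
\item The assumption in Corollary \ref{apriori} holds, for instance, if $N>sp$ and $q<\frac{N(p-1)}{N-sp}$; see \cite{Liu}.
\item The condition $p<\frac2{1-s}$ includes all $p\le2$. It enters only in the last line of the proof of monotonicity, Lemma \ref{mono}. We do not know whether it can be removed there.
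\end{enumerate}
\end{remark}

Section \ref{prelim} collects two elementary lemmas and the facts on weak solutions that we need. Theorems \ref{comp} and \ref{main} are proved in Section \ref{comparison}. Section \ref{appl} treats the local problem and the a priori bounds.

\section{Preliminaries and notation}\label{prelim}

We write $x=(x',x_N)$, and $\zeta=(\zeta_1,\zeta_\perp)\in\R\times\R^{N-2}$ for points of $\R^{N-1}$. Functions independent of $x_N$ are identified with functions on $\R^{N-1}$. The reflection of $x$ at $\{x_N=\lambda\}$ is $x^\lambda=(x',2\lambda-x_N)$. We set $J_1(t)=J(t)$ for $|t|<1$ and $J_1(t)=0$ otherwise. The positive constants $c,C$ may change from line to line.

\subsection{Two elementary lemmas}

\begin{lemma}\label{select}
Let $\Theta\in C([0,T])$ with $\Theta(0)\le0<\eps<\Theta(T)$. Then there are $t_1\in(0,T]$ and $b>0$ such that $\Theta\le\eps$ on $[0,t_1]$ and, with $\psi(t)=b/(t_1-t)$, the function $\Theta-\psi$ has a positive maximum over $[0,t_1)$. At each maximum point $t$ we have $t>0$, $\psi'(t)>0$ and $0<\Theta(t)\le\eps$.
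\end{lemma}

\begin{proof}
Let $t_1$ be the first point where $\Theta=\eps$, and take $b$ small.
\end{proof}

\begin{lemma}\label{flux}
Let $h:\R\to\R$ be bounded and continuous, $\ell>0$, and $h^\ell(r)=\max_{|r'-r|\le\ell}h(r')$. If $\Phi\in C^1(\R)$ and $\Phi,\Phi'\in L^1(\R)$, then
\[
\Big|\int h\,\Phi'\,dr\Big|\le\int\Big(|\Phi'|+\frac4\ell|\Phi|\Big)(h^\ell-h)\,dr .
\]
\end{lemma}

\begin{proof}
Take a partition of unity by piecewise linear functions $\theta_i\ge0$, supported in intervals $I_i$ of length $\ell$, with $\sum_i|\theta_i'|\le4/\ell$. Since $(\theta_i\Phi)'$ has integral zero,
\[
\Big|\int h\,(\theta_i\Phi)'\Big|=\Big|\int\big(\max_{I_i}h-h\big)(\theta_i\Phi)'\Big|\le\int|(\theta_i\Phi)'|\,(h^\ell-h).
\]
Now sum over $i$.
\end{proof}

\subsection{Weak solutions and their properties}

We use the following standard facts; see \cite{IMS} and \cite[Section 3]{J}.
\begin{itemize}
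\item \emph{Weak comparison.} If $\Ls w\le\Ls v$ in $\Omega$ and $(w-v)^+$ vanishes outside a compact subset of $\Omega$, then $w\le v$.
\item \emph{Interior estimates.} If $|w|\le A$ in $\R^N$ and $|\Ls w|\le A$ in $B_{2r}$, then the norms of $w$ in $C^\alpha(B_r)$ and $W^{s,p}(B_r)$ are bounded in terms of $N,s,p,A,r$, for some $\alpha=\alpha(N,s,p)>0$.
\end{itemize}
By the second fact, equations are preserved under uniformly bounded, locally uniform convergence of the solutions and the right-hand sides.

\begin{lemma}\label{bdry}
Let $\Omega$ be open and let $w\in C(\R^N)$ satisfy $0\le w\le A$, $w=0$ outside $\Omega$, and $|\Ls w|\le A$ in $\Omega$. Assume that every point of $\partial\Omega$ lies on the boundary of a unit ball disjoint from $\Omega$. Then $w$ has a modulus of continuity on $\R^N$ depending only on $N,s,p,A$.
\end{lemma}

\begin{proof}
Let $B_1$ be one of these balls, centred at the origin. Let $\varrho$ solve $\Ls\varrho=1$ in $B_4\setminus\overline{B_1}$ with $\varrho=0$ elsewhere. Then $\varrho$ is continuous, positive in the annulus, and bounded there by $C(|x|-1)^s$; see \cite{IMS,DQ}. Put $v=\Lambda\varrho+A1_{\R^N\setminus B_3}$. By \cite[Lemma 2.8]{IMS}, for $\Lambda\geq1$ we have
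\[
\Ls v\ge\Lambda^{p-1}-C(1+\Lambda^{p-2})\quad\text{in }B_2\setminus\overline{B_1}.
\]
For large $\Lambda$ the right-hand side exceeds $A$, and $v\ge A$ outside $B_2$. Weak comparison in $\Omega\cap B_2$ gives $w\le v+\eps$ for every $\eps>0$. Hence $w\le C\operatorname{dist}(\cdot,\R^N\setminus\Omega)^s$, and the interior estimates complete the proof.
\end{proof}

The next lemma is a form of the known fact that weak solutions are viscosity solutions \cite{KKL,BM}. We need it only where the test function has nonzero gradient.

\begin{lemma}\label{visc}
Let $w$ be bounded and continuous, with $\Ls w=F$ near $x_0$ and $F$ continuous. Assume that for some $\xi\neq0$ and all small $z$,
\[
w(x_0+z)\le w(x_0)+\xi\cdot z+C_0|z|^2 .
\]
Then the integral
\[
\int_{\R^N}\big[J(w(x_0)-w(x_0+z))-J_1(-\xi\cdot z)\big]K(z)\,dz
\]
converges absolutely and is at most $F(x_0)$. If instead $w(x_0+z)\ge w(x_0)+\xi\cdot z-C_0|z|^2$, it converges absolutely and is at least $F(x_0)$.
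\end{lemma}

\begin{proof}
It suffices to prove the first statement, and we may take $x_0=0$. For small $r$ let $\phi_r(z)=w(0)+\xi\cdot z+(C_0+1)|z|^2$ in $B_r$ and $\phi_r=w$ elsewhere. We have
\[
|J(a+b)-J(a)|\le C(|a|+|b|)^{p-2}|b|,\qquad
\int_{B_\eps}(|\eta\cdot z|+|z|^2)^{p-2}|z|^2K\,dz\le C\eps^{p-sp},
\]
uniformly for $\eta$ near $\xi$. So the principal value defining $\Ls\phi_r$ converges uniformly near $0$. It is therefore continuous there and agrees with the weak value.

Suppose that $\Ls\phi_r(0)>F(0)$. For small $\rho$, the function $v=\phi_r-\rho^21_{B_r}$ then satisfies $\Ls v\ge F$ in $B_{2\rho}$ and $v\ge w$ outside $B_\rho$. Weak comparison gives $v(0)\ge w(0)$, which is false. Thus
\[
\int\big[J(w(0)-\phi_r(z))-J_1(-\xi\cdot z)\big]K\,dz=\Ls\phi_r(0)\le F(0),
\]
and the integral converges absolutely. Let $r\downarrow0$ and use monotone convergence.
\end{proof}

\section{Comparison principles}\label{comparison}

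\subsection{Comparison with an entire solution}

In this subsection $N\ge2$. Given an integer $n\ge2$, $t>0$ and $D\in(0,1)$, we put
\begin{equation}\label{param}
\delta(\tau)=t\,((D-\tau)^+)^n,\qquad\delta_0=\delta(0),\qquad\kappa=-\delta'(0)=\frac{n\delta_0}{D},\qquad\mu=\sqrt{1+\kappa^2},
\end{equation}
and we define $T:\R^N\to\R^{N-1}$ by $Tz=(z_1-\kappa z_N,z_\perp)$. We call $(z,\zeta)\in\R^N\times\R^{N-1}$ \emph{admissible} if
\[
|\delta_0e_1+\zeta-z'|\le\delta(z_N).
\]
With $\gamma=N-1+sp$, let
\[
k(\zeta)=\int_\R K(\zeta,\tau)\,d\tau=c\,|\zeta|^{-\gamma},\qquad P(\zeta)=(1+|\zeta|)^{-\gamma}.
\]

The following lemma says, roughly, that the measure $K\,dz$ can be carried to $\mu^{sp}k\,d\zeta$ along admissible pairs, while the mass of $\{z_N\le-1\}$ is left free.

\begin{lemma}\label{transport}
Fix an integer $n\ge N+sp$. There are $t_0,c_0>0$, depending only on $N,sp,n$, with the following property. Let $t\in(0,t_0]$ and $D\in(0,1)$. Let $H:\R^N\to\R$ and $h:\R^{N-1}\to\R$ be bounded and continuous, let $h_\infty\ge\sup h$, and assume that
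\[
H(z)\ge h(\zeta)\ \text{ for admissible }(z,\zeta),\qquad H(z)=h_\infty\ \text{ for }z_N\le-1 .
\]
Let $j:\R^{N-1}\to\R$ be bounded, measurable and dependent only on $\zeta_1$, and assume that $(H-j\circ T)K$ and $(h-j)k$ are integrable. Then
\begin{equation}\label{key}
\int_{\R^N}(H-j\circ T)K\,dz\ge\mu^{sp}\int_{\R^{N-1}}(h-j)k\,d\zeta+c_0\int_{\R^{N-1}}(h_\infty-h)P\,d\zeta .
\end{equation}
\end{lemma}

\begin{proof}
All constants depend only on $N,sp,n$. We take $t_0$ so small that $\kappa\le nt\le\frac14$. Since $n-1\ge\gamma$ and $D<1$,
\begin{equation}\label{small}
\kappa\,(D+|\zeta|)^{-\gamma}\le ntD^{n-1-\gamma}P(\zeta)\le nt\,P(\zeta).
\end{equation}
Completing the square shows that the image of $K\,dz$ under $T$ has the density
\[
\rho_1(\zeta)=\int_\R K(\zeta+\kappa\tau e_1,\tau)\,d\tau=\mu^{-1}k(\zeta_1/\mu,\zeta_\perp)\le Ck(\zeta).
\]
Put $g=h_\infty-h\ge0$, $a=D/(2n)$ and $\Sigma=\{|z_N|\le a\}$. The left-hand side of \eqref{key} equals $I_1+I_2+I_3$, where
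\[
I_1=\int_\Sigma(H-h\circ T)K,\qquad I_2=\int_{\R^N\setminus\Sigma}(H-h\circ T)K,\qquad I_3=\int_{\R^{N-1}}(h-j)\rho_1 .
\]
The integrals $I_2$ and $I_3$ converge absolutely, and hence so does $I_1$.

\emph{Step 1: the slab.} For $|\tau|\le a$ we have $\delta_0-\kappa\tau\ge\delta_0/2$ and $\delta''(\tau)\ge n^2\delta_0/(4D^2)=\kappa^2/(4\delta_0)$. By Taylor's formula, $\delta(\tau)\ge\delta_0-\kappa\tau+\kappa^2\tau^2/(8\delta_0)$, and so
\[
\delta(\tau)^2\ge(\delta_0-\kappa\tau)^2+(\kappa\tau/3)^2 .
\]
Thus, for $z\in\Sigma$, the pair $(z,\zeta)$ is admissible whenever $\zeta_1=z_1-\kappa z_N$ and $|\zeta_\perp-z_\perp|\le\kappa|z_N|/3$. In particular $H\ge h\circ T$ on $\Sigma$. Define
\[
h^*(\zeta)=\max_{|r|\le\kappa/6}h(\zeta_1,e^r\zeta_\perp).
\]
Since $|e^r-1|\le\kappa/3$ for such $r$, we even have $H(z)\ge h^*(Tz)$ if $|Tz|\le|z_N|\le a$. Therefore
\begin{equation}\label{I1}
I_1\ge\int_{|\zeta|\le a/2}(h^*-h)(\zeta)\int_{|\zeta|\le|\tau|\le2|\zeta|}K(\zeta+\kappa\tau e_1,\tau)\,d\tau\,d\zeta\ge c\int_{|\zeta|\le a/2}(h^*-h)k\,d\zeta .
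\end{equation}
In particular, the last integral is finite.

\emph{Step 2: outside the slab.} The pair $(z,z'-\delta_0e_1)$ is always admissible. Hence $h_\infty-H(z)\le g(z'-\delta_0e_1)$ for all $z$, while $h_\infty-H(z)=0$ for $z_N\le-1$. Changing variables for each fixed $z_N=\tau$, we get $I_2\ge\int g\,(E+E_0)\,d\zeta$ with
\[
E(\zeta)=\int_{|\tau|>a}\big[K(\zeta+\kappa\tau e_1,\tau)-K(\zeta+\delta_0e_1,\tau)\big]d\tau,\qquad
E_0(\zeta)=\int_{\tau\le-1}K(\zeta+\delta_0e_1,\tau)\,d\tau .
\]
Clearly $E_0\ge cP$. For $|\tau|>a$ we have $\delta_0\le2\kappa|\tau|$, so the integrand of $E$ is bounded in modulus by $C\kappa K(\zeta,\tau)$. Thus $|E|\le C\kappa(D+|\zeta|)^{-\gamma}$, and \eqref{small} gives
\begin{equation}\label{I2}
I_2\ge(c-Ct)\int gP\,d\zeta .
\end{equation}

\emph{Step 3: restoring the isotropy.} We claim that
\begin{equation}\label{I3}
I_3\ge\mu^{sp}\int(h-j)k\,d\zeta-Ct\int gP\,d\zeta-C\kappa\int_{|\zeta|\le a/2}(h^*-h)k\,d\zeta .
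\end{equation}
If $N=2$, then $\rho_1=\mu^{sp}k$ and the claim is clear. Let $N\ge3$. For $1\le\theta\le\mu$ put $\rho_\theta(\zeta)=\theta^{2-N}\rho_1(\zeta_1,\zeta_\perp/\theta)$. Then $\rho_\mu=\mu^{sp}k$ and $\theta\,\partial_\theta\rho_\theta=-\dv_\perp(\rho_\theta\zeta_\perp)$, where $\dv_\perp$ is the divergence in $\zeta_\perp$. Hence
\[
\rho_1=\mu^{sp}k+\dv_\perp(\beta\zeta_\perp),\qquad\beta=\int_1^\mu\rho_\theta\,\frac{d\theta}\theta,\qquad|\beta|+|\zeta||\nabla\beta|\le C\kappa^2k .
\]
Choose $\chi\in C_c^\infty(B_{a/2})$ with $\chi=1$ on $B_{a/4}$ and $|\chi|+|\zeta||\nabla\chi|\le C$. Set
\[
b_1=\dv_\perp(\chi\beta\zeta_\perp),\qquad b_2=\dv_\perp((1-\chi)\beta\zeta_\perp).
\]
Both functions are bounded in modulus by $Ck$, so $(h-j)b_i$ is integrable. For fixed $\zeta_1\ne0$, both have integral zero with respect to $\zeta_\perp$. Since $j$ is constant on such a slice, we may replace $h-j$ there by $h$ or by $-g$.

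We have $|b_2|\le C\kappa^2(D+|\zeta|)^{-\gamma}$, so by \eqref{small}
\[
\int(h-j)b_2\,d\zeta=-\int g\,b_2\,d\zeta\ge-Ct\int gP\,d\zeta .
\]
For $b_1$ we write $\zeta_\perp=e^r\vartheta$ with $|\vartheta|=1$. Then
\[
b_1\,d\zeta_\perp=\partial_r\Phi\,dr\,d\vartheta,\qquad\Phi=e^{(N-2)r}\chi\beta,\qquad|\Phi|+|\partial_r\Phi|\le C\kappa^2e^{(N-2)r}k\,1_{B_{a/2}} .
\]
We apply Lemma \ref{flux} with $\ell=\kappa/6$ for each fixed $\zeta_1\neq0$ and $\vartheta$, and integrate. This gives
\[
\int(h-j)b_1\,d\zeta\ge-C\kappa\int_{|\zeta|\le a/2}(h^*-h)k\,d\zeta ,
\]
which proves \eqref{I3}.

Adding \eqref{I1}, \eqref{I2} and \eqref{I3}, and taking $t_0$ small, we obtain \eqref{key}.
\end{proof}

The next lemma does not involve an equation. Let $u$ on $\R^N$ and $U$ on $\R^{N-1}$ be bounded and uniformly continuous, with $0\le u\le U$ and $u=0$ on $\{x_N\le0\}$. Let $\cH$ be the closure, under locally uniform convergence, of the set of translates of the pair $(u,U)$ in the variables $x'$. By the Arzel\`a--Ascoli theorem, $\cH$ is compact. With $\phi(\tau)=((1-\tau)^+)^n$ we define
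\begin{equation}\label{Theta}
\Theta(t)=\sup\big\{u(x)-U(y):\ x_N\ge0,\ y\in\R^{N-1},\ |x'-y|\le t\phi(x_N)\big\},\qquad t\ge0 .
\end{equation}
This function is continuous and nondecreasing, and $\Theta(0)\le0$.

\begin{lemma}\label{touch}
Let $\psi$ be smooth, and assume that $\Theta-\psi$ has a local maximum at $t>0$, with $\psi'(t)>0$ and $m:=\Theta(t)>0$. Then there are $(w,W)\in\cH$, $x_0\in\R^N$ and $y_0\in\R^{N-1}$ such that
\[
w(x_0)=W(y_0)+m,\qquad D:=1-x_{0,N}\in(0,1).
\]
Moreover, after a rotation of $\R^{N-1}$ and in the notation \eqref{param}, we have $y_0-x_0'=\delta_0e_1$ and:
\begin{enumerate}
\item $w(x_0+z)\le W(y_0+\zeta)+m$ for all admissible $(z,\zeta)$;
\item with $\xi=\psi'(t)D^{-n}>0$, for small $z$ and $\zeta$,
\[
w(x_0+z)\le w(x_0)-\xi(z_1-\kappa z_N)+C|z|^2,\qquad W(y_0+\zeta)\ge W(y_0)-\xi\zeta_1-C|\zeta|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Along a maximizing sequence in \eqref{Theta} we eventually have $0<x_N<1$. Translating to $x'=0$ and passing to a subsequence, we find $(w,W)\in\cH$ and $x_0,y_0$ with $w(x_0)-W(y_0)=m$ and $|x_0'-y_0|\le t\phi(x_{0,N})=\delta_0$. Since $w(x_0)>0$, we have $x_{0,N}>0$. Since $w\le W$, we have $x_{0,N}<1$.

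Every pair in $\cH$ satisfies
\begin{equation}\label{two}
w(x)-W(y)\le\Theta(t')\qquad\text{if }x_N\ge0\text{ and }|x'-y|\le t'\phi(x_N).
\end{equation}
As $\Theta(t')<m$ for $t'<t$, it follows that $|x_0'-y_0|=\delta_0$. We rotate so that $y_0-x_0'=\delta_0e_1$. The first assertion is then \eqref{two} with $t'=t$ at points with $x_N\ge0$, and it is trivial at points with $x_N<0$. For $(x,y)$ near $(x_0,y_0)$, \eqref{two} gives
\[
w(x)-W(y)\le m-\psi(t)+\psi\Big(\frac{|x'-y|}{\phi(x_N)}\Big).
\]
The right-hand side is smooth there, and equality holds at $(x_0,y_0)$. Expanding in $x$ and in $y$ separately gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
If $N=1$, then $U$ is constant and the inequality is trivial. Let $N\ge2$, and take $n,t_0,c_0$ from Lemma \ref{transport}. The functions $u$ and $U$ are uniformly continuous by Lemma \ref{bdry} and the interior estimates. Every pair in $\cH$ solves the same equations as $(u,U)$. We claim that
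\begin{equation}\label{claim}
\Theta(t_0)\le0 .
\end{equation}

Otherwise, for each small $\eps>0$, Lemma \ref{select} provides $t\in(0,t_0)$ and $\psi$ to which Lemma \ref{touch} applies, with $m\le\eps$. Write $w_0=w(x_0)$ and $W_0=W(y_0)=w_0-m$, and set
\begin{gather*}
H(z)=J(w_0-w(x_0+z)),\qquad h(\zeta)=J(W_0-W(y_0+\zeta)),\\
h_\infty=J(w_0),\qquad j(\zeta)=J_1(\xi\zeta_1).
\end{gather*}
By the second part of Lemma \ref{touch}, Lemma \ref{visc} and Fubini's theorem,
\[
\int(H-j\circ T)K\,dz\le f(w_0),\qquad\int(h-j)k\,d\zeta\ge f(W_0)\ge0,
\]
and both integrals converge absolutely. By the first part of Lemma \ref{touch}, and since $W\ge0$ and $w=0$ on $\{x_N\le0\}$, the hypotheses of Lemma \ref{transport} hold. As $\mu\ge1$, we obtain
\begin{equation}\label{gain}
f(w_0)-f(W_0)\ge c_0\int\big[J(w_0)-J(W_0-W(y_0+\zeta))\big]P(\zeta)\,d\zeta .
\end{equation}

The bracket is at least $w_0^{p-1}-W_0^{p-1}>0$. So (F) yields $\omega(w_0)\ge c$, and hence $w_0\ge a_0$ for some $a_0>0$ independent of $\eps$. For $\eps\le a_0/2$, uniform continuity gives $W\ge a_0/4$ on a ball around $y_0$ whose radius is independent of $\eps$. The right-hand side of \eqref{gain} is therefore bounded below by a positive constant. The left-hand side tends to zero as $\eps\to0$. This contradiction proves \eqref{claim}.

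For $R>0$, the functions $u(R\,\cdot)$ and $U(R\,\cdot)$ satisfy our assumptions with $R^{sp}f$ in place of $f$, and $t_0$ does not depend on $f$. Thus \eqref{claim} gives
\[
u(x)\le U(y)\qquad\text{whenever }0\le x_N\le R\text{ and }|x'-y|\le t_0R\,(1-x_N/R)^n .
\]
Letting $R\to\infty$, we get $\sup u\le\inf U$.

Finally, let $u$ be nondecreasing in $x_N$. Then $u(\cdot+re_N)$ converges locally uniformly, as $r\to\infty$, to a bounded entire solution $U\ge u$ independent of $x_N$. Hence $\sup U=\sup u\le\inf U$. So $U$ is the constant $\sup u$, and its equation reads $f(\sup u)=0$.
\end{proof}

\subsection{Comparison with reflections}

We use moving planes. The splitting of the kernel below is the one in \cite{CL}. Doubling the variables lets us apply it without regularity beyond continuity.

\begin{lemma}\label{mono}
Under the assumptions of Theorem \ref{main}, $u$ is nondecreasing in $x_N$.
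\end{lemma}

\begin{proof}
Now let $\cH$ be the closure of the set of translates of $u$ in the variables $x'$. By Lemma \ref{bdry}, it is a compact set of bounded solutions of \eqref{P}. The function
\[
\Theta(\lambda)=\sup_{x_N\le\lambda}\big(u(x)-u(x^\lambda)\big),\qquad\lambda\ge0,
\]
is continuous and nonnegative, with $\Theta(0)=0$. We have to show that $\Theta\equiv0$. Suppose that $\Theta(\lambda_*)>0$. For small $\eps>0$, take $t_1\le\lambda_*$ and $\psi$ from Lemma \ref{select}.

\emph{Step 1: an inequality at a contact point.} For $\Lambda>0$ we maximize
\[
w(x)-w(y)-\psi\Big(\frac{x_N+y_N}2\Big)-\Lambda|x'-y'|^2
\]
over $w\in\cH$ and $x,y\in\R^N$ with $x_N\le y_N$ and $0\le\frac{x_N+y_N}2<t_1$. The supremum is at least $\max(\Theta-\psi)>0$, and positive values require $x_N>0$. By compactness and translation invariance, it is attained at some $(w_\Lambda,x_\Lambda,y_\Lambda)$ with $x_\Lambda'=0$. Along a sequence $\Lambda\to\infty$, these triples converge to $(w,x,x^\lambda)$, where $\lambda$ maximizes $\Theta-\psi$ and
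\[
m:=w(x)-w(x^\lambda)=\Theta(\lambda)\in(0,\eps].
\]
In particular $x_N>0$ and $d:=\lambda-x_N>0$.

Let $\bar z=(z',-z_N)$. For large $\Lambda$, varying the two points separately gives
\[
w_\Lambda(x_\Lambda+z)\le w_\Lambda(x_\Lambda)+\xi\cdot z+C|z|^2,\qquad w_\Lambda(y_\Lambda+\bar z)\ge w_\Lambda(y_\Lambda)+\xi\cdot z-C|z|^2
\]
for small $z$, with the same vector $\xi$. Its last component is $\psi'/2>0$. By Lemma \ref{visc}, $f(w_\Lambda(x_\Lambda))-f(w_\Lambda(y_\Lambda))$ is at least
\[
\int\big[J(w_\Lambda(x_\Lambda)-w_\Lambda(x_\Lambda+z))-J(w_\Lambda(y_\Lambda)-w_\Lambda(y_\Lambda+\bar z))\big]K(z)\,dz .
\]
The integrand is nonnegative for $|z|<d/2$, because $(x_\Lambda+z,y_\Lambda+\bar z)$ is a competitor with the same penalty terms. Fatou's lemma therefore applies. With $w_0=w(x)$ and the decreasing function $G(t)=J(w_0-t)$, it gives
\[
f(w_0)-f(w_0-m)\ge\int_{\R^N}\big[G(w(X))-G(w(X^\lambda)+m)\big]K(x-X)\,dX .
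\]

For $X_N<\lambda$ put $a=w(X)$, $b=w(X^\lambda)$, $K_1=K(x-X)$ and $K_2=K(x-X^\lambda)$. Then $a\le b+m$ and $K_1\ge K_2$. The contributions of $X$ and $X^\lambda$ add up to
\[
[G(a)-G(b+m)](K_1-K_2)+[G(a)-G(a+m)]K_2+[G(b)-G(b+m)]K_2 ,
\]
and all three terms are nonnegative. Since $a=0$ for $X_N<0$, we conclude that
\begin{equation}\label{refl}
f(w_0)-f(w_0-m)\ge A_1+A_2,
\end{equation}
where
\begin{align*}
A_1&=\int_{X_N<0}\big[J(w_0)-J(w_0-w(X^\lambda))\big](K_1-K_2)\,dX,\\
A_2&=\int_{X_N<\lambda}\big[J(w_0-w(X))-J(w_0-w(X)-m)\big]K_2\,dX .
\end{align*}

\emph{Step 2: the limit $\eps\to0$.} The constants in this step are independent of $\eps$. Restricting $A_2$ to $\{X_N<0\}$, we find
\[
A_2\ge c\lambda^{-sp}\big(w_0^{p-1}-(w_0-m)^{p-1}\big).
\]
By (F) and \eqref{refl}, it follows that $\omega(w_0)\ge c\lambda^{-sp}$. Since $w_0\le\sup u$ and $\lambda\le\lambda_*$, this yields $\lambda\ge c$ and $w_0\ge c$. For small $\eps$, the left-hand side of \eqref{refl} is then at most $Cm$.

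Along a sequence $\eps\to0$, the functions $w$ converge to some $w_\infty\in\cH$, and $w_\infty\not\equiv0$ because $x$ stays bounded. The function $w_\infty$ cannot vanish identically on $\{x_N>2\lambda_*\}$, since otherwise $\Ls w_\infty<0\le f(0)$ there. Moreover, $|x-X^\lambda|^2-|x-X|^2=4d(\lambda-X_N)$, so that
\[
K_1-K_2\ge c\,d\,(1+|X|)^{-N-sp-2}\qquad\text{for }X_N<0 .
\]
Hence $A_1\ge cd$ along this sequence.

Finally, let $\nu=\max\{p-1,1\}$. We have $J(\tau)-J(\tau-m)\ge cm^\nu$ for $|\tau|\le\sup u$, and $\int_{X_N<\lambda}K_2\,dX=c\,d^{-sp}$. So \eqref{refl} gives
\[
d+m^\nu d^{-sp}\le Cm .
\]
Thus $d\le Cm$, and then $m^{\nu-sp}\le Cm$. This is impossible for $m\to0$, because $p<\frac2{1-s}$ means that $\nu-sp<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Lemma \ref{mono} with Theorem \ref{comp}.
\end{proof}

\section{The local problem and a priori bounds}\label{appl}

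For the $p$-Laplacian we use the interior and boundary $C^{1,\alpha}$ estimates for bounded solutions with bounded right-hand side \cite{Lie}. For Lipschitz $f$, solutions are $C^2$ near every interior point at which the gradient does not vanish. For $p>2$ we use two further results.
\begin{itemize}
\item Harnack's inequality holds for nonnegative solutions of $-\Delta_pW=VW^{p-1}$ with bounded $V$; see \cite{Tru}.
\item If $f$ is positive and locally Lipschitz on $(0,\infty)$, and $w\le W$ are positive $C^1$ solutions of $-\Delta_pv=f(v)$ in a ball, then $w<W$ or $w\equiv W$; see \cite{DS}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{local}]
Extend $u$ by zero and let $U=\lim_{x_N\to\infty}u$. Both functions are Lipschitz, and $-\Delta_pU=f(U)$ in $\R^N$. It suffices to show that $\sup u\le\inf U$, and we may assume that $N\ge2$. Let $\Theta$ be given by \eqref{Theta}, and put $\kappa_0=(\min\{1,p-1\}/N)^{1/2}$. We shall prove that
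\begin{equation}\label{claimloc}
\Theta(t)\le0\quad\text{for }0\le t<\kappa_0/2,\quad\text{when }n=2 .
\end{equation}
Since $\kappa_0$ does not depend on $f$, the scaling argument in the proof of Theorem \ref{comp} then gives the result.

\emph{Step 1: an inequality at a contact point.} Let $n\ge2$, and consider the situation of Lemma \ref{touch} with $t\le\kappa_0/n$, so that $\kappa\le\kappa_0$. Write $w_0=w(x_0)$ and $W_0=W(y_0)$. We have $\nabla w(x_0)=-\xi(e_1-\kappa e_N)$ and $\nabla W(y_0)=-\xi e_1$, so both functions are $C^2$ near these points. Put
\[
Sz=(z_1-\kappa z_N,\mu z_\perp),\qquad\sigma(z)=\frac{\delta''(0)}2z_N^2-\frac{(\mu-1)^2}{2\delta_0}|z_\perp|^2 .
\]
For each $\eta>0$ and small $z$, Taylor's formula shows that $z$ and $\zeta=Sz+(\sigma(z)-\eta|z|^2)e_1$ form an admissible pair. Hence
\[
D^2w(x_0)\le S^TD^2W(y_0)S-\xi D^2\sigma .
\]
Let $e=(e_1-\kappa e_N)/\mu$ and $A=I+(p-2)e\otimes e$. Then $\Delta_pw(x_0)=(\mu\xi)^{p-2}\tr(AD^2w(x_0))$ and $SAS^T=\mu^2(I+(p-2)e_1\otimes e_1)$. Since $\delta''(0)\ge\kappa^2/(2\delta_0)$, $\mu-1\le\kappa^2/2$ and $\kappa\le\kappa_0$, we also have
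\[
\tr(AD^2\sigma)\ge\min\{1,p-1\}\,\delta''(0)-(N-2)\frac{\kappa^4}{4\delta_0}\ge\frac12\min\{1,p-1\}\,\delta''(0).
\]
The equations for $w$ and $W$ now give
\begin{equation}\label{gainloc}
f(w_0)-f(W_0)\ge(\mu^p-1)f(W_0)+c\,\xi^{p-1}\delta''(0),\qquad c=c(p)>0 .
\end{equation}

\emph{Step 2: the case $p\le2$.} Here $\xi\le\|\nabla U\|_\infty$ and $\xi\delta''(0)\ge n(n-1)\,t\psi'(t)$. Since $f$ is nonnegative and locally Lipschitz, \eqref{gainloc} yields
\begin{equation}\label{ode}
t\psi'(t)\le C_n\Theta(t),\qquad C_n=\frac C{n(n-1)},
\end{equation}
with $C$ independent of $n$. It follows that, for any $B>C_n$,
\begin{equation}\label{impl}
\Theta^+(t)=o(t^B)\ \text{ as }t\to0\quad\Longrightarrow\quad\Theta\le0\ \text{ on }[0,\kappa_0/n).
\end{equation}
Indeed, otherwise a positive multiple $\psi$ of $t^B/(\kappa_0/n-t)$ touches $\Theta$ from above at a point of $(0,\kappa_0/n)$. At this point $t\psi'\ge B\Theta>0$, which contradicts \eqref{ode}.

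Since $u\le U$ and $U$ is Lipschitz, we have $\Theta(t)\le Ct$. So \eqref{impl} applies with $B=\frac12$ if $n$ is large. Using this for $u(2\,\cdot)$ and $U(2\,\cdot)$, we find $r>0$ such that $u(x)\le U(y)$ whenever $x_N\le1$ and $|x'-y|\le r$. For $n=2$ we therefore have $\Theta\le0$ near $0$, and \eqref{impl} with $B=C_2+1$ proves \eqref{claimloc}.

\emph{Step 3: the case $p>2$.} Let $n=2$ and suppose that \eqref{claimloc} fails. For each small $\eps$, Lemmas \ref{select} and \ref{touch} give a contact point with $m\le\eps$. We translate so that $y_0=0$. Then $x_0$ stays bounded. Note that $W>0$ by Harnack's inequality, because $W\ge w\not\equiv0$.

We first show that $W_0$ stays away from zero. Suppose that $W_0\to0$ along a sequence. By Harnack's inequality and $f(t)=o(t^{p-1})$, a subsequence of $W/W_0$ converges locally uniformly to a positive entire $p$-harmonic function, and hence to $1$. By the boundary estimates, $w/W_0$ converges along a further subsequence, locally uniformly in $\overline{\R^N_+}$, to a $p$-harmonic function $v$ with $0\le v\le1$ and $v=0$ on $\partial\R^N_+$. The boundary estimates on large half balls force $v\equiv0$. This contradicts $w_0>W_0$.

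Thus $f(W_0)\ge c>0$. Letting $\eps\to0$ in \eqref{gainloc}, we get $\kappa\to0$, and so $\delta_0\to0$. In the limit we find $(w,W)\in\cH$ and a point of $\R^N_+$ at which $w=W>0$. Then $W>0$ everywhere, and the strong comparison principle of \cite{DS} gives $w\equiv W$ in $\R^N_+$. This contradicts $w=0$ on $\partial\R^N_+$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corloc}]
A bounded solution has bounded gradient. A bounded positive solution is therefore nondecreasing in $x_N$ in each of the following cases:
\begin{itemize}
\item $p=2$ and $f$ is locally Lipschitz with $f(0)\ge0$, by \cite{Dan,BCN97};
\item $1<p<2$ and $f$ is locally Lipschitz on $[0,\infty)$ and positive on $(0,\infty)$, by \cite{FMRS};
\item $p>2$ and $f(t)=t^q$ with $q>p-1$, by \cite{FMS}.
\end{itemize}
So Theorem \ref{local} gives $f(\sup u)=0$, which proves the second statement. For $p=2$, a bounded positive solution with $f(\sup u)\le0$ depends only on $x_N$ by \cite{BCN93}. This proves the first statement.
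\end{proof}

\begin{proof}[Proof of Corollary \ref{apriori}]
We use the blow-up argument of \cite{GS}. Suppose that there are solutions $u_i$ with $M_i=u_i(x_i)=\max u_i\to\infty$. Put
\[
r_i^{sp}=\frac{M_i^{p-1-q}}{a(x_i)}\to0,\qquad w_i(x)=\frac{u_i(x_i+r_ix)}{M_i},\qquad\Omega_i=\frac{\Omega-x_i}{r_i}.
\]
Then $0\le w_i\le1=w_i(0)$. In $\Omega_i$, the function $\Ls w_i$ is uniformly bounded and equals $w_i^q+o(1)$, uniformly on bounded sets. For large $i$, Lemma \ref{bdry} applies to $\Omega_i$, so the $w_i$ are equicontinuous on $\R^N$. Along a subsequence, $\Omega_i$ converges to $\R^N$ or to a half space, and $w_i$ converges to a bounded solution of $\Ls w=w^q$ in that set. The limit vanishes outside that set, and $w(0)=1$. The whole space is excluded by assumption, and a half space is excluded by Theorem \ref{main}.
\end{proof}

\end{document}
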